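# Every root of the Alexander polynomial deforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture that the abelian SL(2,ℂ)-representation of a knot group at any root of the Alexander polynomial is a limit of irreducible representations. More generally, for every simply connected complex semisimple group, we determine exactly which regular diagonal representations of a knot group are such limits. We also treat links and sums of irreducible representations. No assumption is made on multiplicities. In contrast, we construct two-bridge knots with a root on the unit circle at which there is no irreducible deformation in either SU(2) or SL(2,ℝ). This answers a question of Frohman and Klassen in the negative.

## 1. Introduction

Let $K$ be a knot in an integral homology sphere, with group $\Gamma$, meridian $\mu$, abelianization $\varphi:\Gamma\to\mathbb Z$ and Alexander polynomial $\Delta_K$. Put
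$$\rho_\lambda=\operatorname{diag}(\lambda^{\varphi},\lambda^{-\varphi}):\Gamma\to \mathrm{SL}(2,\mathbb C).$$
Burde [Bu] and de Rham [dR] showed that a non-abelian upper triangular representation $\rho_\lambda^z$ with diagonal $\rho_\lambda$ exists if and only if $\Delta_K(\lambda^2)=0$. This condition is necessary for $\rho_\lambda$ to be a limit of irreducible representations. It has been conjectured to be sufficient; see Heusener's survey [Heu, §4].

### Previous results

- **Simple roots.** Frohman and Klassen [FK] obtained SU(2) and SL(2,ℝ) deformations at simple roots on the unit circle, and asked about multiple roots. Heusener, Porti and Suárez [HPS] proved the conjecture for all simple roots; see also [HP1].
- **Multiple roots on the unit circle.** Herald [Her] and Heusener–Kroll [HK] obtained SU(2) deformations where the signature function jumps. Bénard and Conway [BC] have related results for links. Liu [Li] obtained SL(2,ℝ) deformations at roots of odd order, for knots in $S^3$.
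- **Higher rank.** Heusener and Medjerab [HM] treated symmetric powers of $\rho_\lambda^z$ at simple roots. Ben Abdelghani and Heusener [BH2] treated $\mu\mapsto\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with distinct $\lambda_i$, assuming that each $\lambda_i/\lambda_{i+1}$ is a simple root and that $\lambda_i/\lambda_j$ is not a root for $|i-j|\ge2$. Certain representations with a repeated eigenvalue are treated in [BH1].
- **Sums of two irreducibles.** For infinitesimally regular summands, Heusener and Porti [HP2] showed that a zero of a twisted Alexander polynomial is necessary. For non-isomorphic summands they showed that a simple zero is sufficient.

### New results

Write $r_n:\mathrm{SL}(2,\mathbb C)\to\mathrm{SL}(n,\mathbb C)$ for the irreducible representation.

**Theorem A.** *If $\lambda^2$ is a root of $\Delta_K$, of any multiplicity, then $\rho_\lambda$ is a limit of irreducible representations. Moreover, there is a non-abelian $\rho_\lambda^z$ such that $r_n\circ\rho^z_\lambda$ is a limit of irreducible representations for every $n\ge2$.*

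From now on $G$ is a simply connected complex semisimple group of rank $r$. A representation into $G$ is *irreducible* if its image lies in no proper parabolic subgroup. An element of $G$ is *regular* if its centralizer has dimension $r$.

**Theorem B.** *Let $K$ be an $m$-component link in an integral homology sphere whose multivariable Alexander polynomial is not identically zero (for example, any knot). Let $\rho$ be the abelian representation sending the meridians to regular elements $g_1,\dots,g_m$ of a maximal torus $T\subset G$. Then $\rho$ is a limit of irreducible representations if and only if the roots $\alpha$ of $G$ with*
$$\Delta_K(\alpha(g_1),\dots,\alpha(g_m))=0$$
*span $X^*(T)\otimes\mathbb Q$.*

*In particular, for a knot, $\mu\mapsto\operatorname{diag}(\lambda_1,\dots,\lambda_n)\in\mathrm{SL}(n,\mathbb C)$ with distinct $\lambda_i$ is such a limit if and only if the graph on $\{1,\dots,n\}$ that joins $i$ to $j$ when $\Delta_K(\lambda_i/\lambda_j)=0$ is connected.*

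**Theorem C.** *Let $\rho=\rho_1\oplus\dots\oplus\rho_k$ be an $\mathrm{SL}(n,\mathbb C)$-representation of a knot group, with $\rho_i$ irreducible of dimension $n_i$ and $\rho(\mu)$ regular. Suppose that the $\mathrm{GL}(n_i,\mathbb C)$-character variety has dimension at most $n_i$ at $\rho_i$. Suppose also that for $i\ne j$ the order $\Delta_{ij}(t)$ of $H_1(\Gamma;\rho_i\otimes\rho_j^*\otimes\mathbb C[t^{\pm1}])$ is nonzero. Then $\rho$ is a limit of irreducible representations if and only if the graph that joins $i$ to $j$ when $\Delta_{ij}(1)=0$ is connected.*

The analogue of Theorem A for real forms is false.

**Theorem D.** *There are two-bridge knots $K$ and $\lambda$ with $|\lambda|=1$ and $\Delta_K(\lambda^2)=0$ such that some neighbourhood of the character of $\rho_\lambda$ contains no real-valued irreducible character. In particular, it contains no irreducible SU(2) or SL(2,ℝ) character.*

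### The general criterion

Let $M$ be a compact connected oriented 3-manifold whose boundary consists of $m\geq1$ tori. Let $\Gamma=\pi_1M$, and choose a primitive peripheral element $\mu_j$ on each torus. Let $\rho:\Gamma\to G$ have closed conjugation orbit, with every $\rho(\mu_j)$ regular.

The centralizer of $\rho$ is reductive. The Lie algebra of the centralizer of a regular element is a limit of Cartan subalgebras, so it is abelian. Hence the identity component $S$ of the centralizer of $\rho$ is a torus. Put $d=\dim S$ and $L=Z_G(S)$, and decompose
$$\mathfrak g=\mathfrak l\oplus\bigoplus_{\chi\ne0}\mathfrak g_\chi$$
into $S$-weight spaces. These are $\Gamma$-modules through $\operatorname{Ad}\rho$. Call $\chi\neq0$ *resonant* if $H^1(\Gamma;\mathfrak g_\chi)\ne0$.

**Theorem E.** *If $\rho$ is a limit of irreducible representations, then the resonant weights span $X^*(S)\otimes\mathbb Q$. The converse holds provided that:*

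*(a) $\dim_\rho\operatorname{Hom}(\Gamma,L)\le mr+\dim L-d$;*

*(b) there is a homomorphism $\varphi:\Gamma\to\mathbb Z$ such that, for each $\chi\ne0$, $H^1(\Gamma;\mathfrak g_\chi\otimes z^\varphi)=0$ for all but finitely many $z\in\mathbb C^*$.*

Condition (a) says that the $L$-representations near $\rho$, up to conjugacy, have at most the expected dimension $mr$.

These theorems concern the existence of deformations. They make no smoothness claim, and they do not cover representations that are non-regular on the boundary, such as those of [BH1].

**Method.** The proofs for simple roots show that a non-semisimple representation is a smooth point. We instead describe the representation variety near $\rho$ by the critical points of a family of $S$-invariant functions (§4). An explicit perturbation of this family has solutions corresponding to irreducible representations. The difficulty is that they might collapse onto the reducible locus as the perturbation is removed. A residue argument (§2) prevents this: it forces the perturbed solutions to meet a fixed compact set disjoint from that locus (§3).

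## 2. A residue lemma

The following lemma is in the spirit of the global residue theorem.

**Lemma 2.1.** *Let $C$ be an irreducible complex affine variety of dimension $d\ge 1$. For $1\le i\le d$, let $\phi_i$ be a finite sum of squared moduli of regular functions, with zero set $D_i$. Suppose that $p\in C$ is a smooth point with holomorphic coordinates $u_1,\dots,u_d$, centred at $p$, in which $D_i=\{u_i=0\}$. Let $U$ be a Euclidean open neighbourhood of $p$ such that $U\cap\{\max_i\phi_i\le\delta\}$ is compact. Then the image of $\phi=(\phi_1,\dots,\phi_d):U\to\mathbb R^d$ contains $(0,\delta)^d$.*

*Proof.* The set $A=U\cap\bigcap D_i$ is compact and open in an affine variety, so it is finite. Choose a regular function $g$ with $g(p)=1$ and $g=0$ on $A\setminus\{p\}$.

Let $\tilde C\to C$ be a resolution that is an isomorphism over the smooth locus, and let $\tilde U$ be the preimage of $U$. Let $E$ be the reduced divisorial part of the preimage of $\bigcup D_i$. The direct image of $K_{\tilde C}(E)$ is coherent on an affine variety, so it is globally generated. Hence there is a rational $d$-form $\omega$ on $\tilde C$, regular off $E$, which near $p$ equals
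$$h(u)\,\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_d}{u_d},\qquad h(0)=1 .$$

For a smooth compactly supported $d$-form $\theta$ on $(0,\delta)^d$ with integral $1$, put
$$I_k=\int_{\tilde U}\phi^*\theta\wedge g^k\omega .$$
The integrand is smooth and compactly supported. Two choices of $\theta$ differ by the differential of a compactly supported form, and $g^k\omega$ is closed off $E$. By Stokes' theorem, $I_k$ is independent of $\theta$.

The set $\phi(U)\cap(0,\delta)^d$ is closed in $(0,\delta)^d$. If it omitted a point, we could support $\theta$ in its complement, and every $I_k$ would vanish.

Now take a closed coordinate polydisc $P\subset U$ about $p$ on which $|g|>1/2$. If $\theta$ is supported close enough to the origin, the support of $\phi^*\theta$ lies in the disjoint union of $\operatorname{int}P$ and $\{|g|<1/2\}$. The second set contributes $O(2^{-k})$ to $I_k$.

On $P$ consider the homotopy $\phi_i^s=(1-s)\phi_i+s|u_i|^2$. Each $\phi_i^s$ vanishes exactly on $\{u_i=0\}$, and $\max_i\phi_i^s$ has a positive lower bound on $\partial P\times[0,1]$. For $\theta$ supported close enough to the origin, the forms $(\phi^s)^*\theta$ are therefore all supported in one compact subset of $\operatorname{int}P\setminus\bigcup D_i$. By Stokes' theorem we may compute the contribution of $P$ at $s=1$, where Cauchy's formula gives $\pm(2\pi i)^d$. So $I_k\ne0$ for large $k$. ∎

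## 3. A bifurcation theorem

Let $S$ be a complex torus of dimension $d\ge1$, and let $V$ be a finite-dimensional $S$-module with $V\cong V^*$. Let $S$ act trivially on $B=\mathbb C^b$. A holomorphic germ at the origin is called invariant, or equivariant, if its Taylor polynomials are. A point is *stable* if its orbit is closed and its stabilizer is finite.

Choose coordinates adapted to the weight spaces. A finite set of monomials generating the invariant ring defines the quotient map
$$\pi:B\times V\to\mathcal Q=(B\times V)/\!/S\subset\mathbb C^N .$$
We use three standard facts.

**(T1)** A point is non-stable if and only if some nontrivial one-parameter subgroup pairs non-negatively with all weights in its support. Consequently, an equivariant holomorphic germ between $S$-modules sends non-stable points to non-stable points.

**(T2)** Let $\mathcal M$ be the closed set of points of minimal norm in their orbits. It meets every closed orbit, and $\pi|_{\mathcal M}$ is proper. If $z$ is a fixed point, it is the only point of $\mathcal M$ over $\pi(z)$. (See [KN].)

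**(T3)** For $q\in\mathcal Q$, let $E(q)\subset X^*(S)_{\mathbb Q}$ be the span of the weights in the support of the closed orbit over $q$. Equivalently, $E(q)$ is spanned by the weights of the variables occurring in those generating monomials that are nonzero at $q$. A point $z$ is stable if and only if $\dim E(\pi z)=d$. Also, $E(q)=0$ if and only if $q$ is the image of a fixed point.

Let $f(t,v)$ be an invariant holomorphic germ on $B\times V$ with $d_vf(0)=0$, and put
$$Z=\{(t,v):d_vf(t,v)=0\}.$$
At a fixed point $z\in Z^S$ the Hessian $d_v^2f(z)$ is invariant, so its kernel is an $S$-module. Let $Y\subset Z^S$ be the analytic set where the weights of this kernel span $X^*(S)_{\mathbb Q}$.

**Lemma 3.1.** *Let invariant holomorphic functions $F_j$ converge uniformly to $f$ near a fixed point $z$. If $z_j\to z$ are stable points with $d_vF_j(z_j)=0$, then $z\in Y$.*

*Proof.* Clearly $z\in Z$. If $z\notin Y$, some nontrivial one-parameter subgroup $\nu$ acts trivially on the kernel of the Hessian. Write $V=V^\nu\oplus V_1$, with $V_1$ the sum of the nonzero $\nu$-weight spaces. The Hessian is block diagonal, and its $V_1$-block is invertible.

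By invariance, $\partial_{v_1}F_j$ vanishes on $\{v_1=0\}$. Hence $|\partial_{v_1}F_j|\ge c|v_1|$, with $c>0$, on a fixed neighbourhood of $z$ for all large $j$. So $z_j$ is fixed by $\nu$, contradicting stability. ∎

**Theorem 3.2.** *If $0\in Y$ and $\dim_0Y\le b-d$, then $0$ is a limit of stable points of $Z$.*

*Proof.*

**Step 1: choices.** Choose a basis $\chi_1,\dots,\chi_d$ of $X^*(S)_{\mathbb Q}$ among the weights of $\ker d_v^2f(0)$. The Hessian pairs the equidimensional spaces $V_\chi$ and $V_{-\chi}$, so $-\chi_i$ also occurs in the kernel. Write $v=(x,y,w)$, where $x_i$ and $y_i$ are coordinates along kernel vectors of weights $\chi_i$ and $-\chi_i$, and $w$ lies in a complementary submodule. That submodule is self-dual, so it carries a nondegenerate invariant quadratic form $Q$. Put $u_i=x_iy_i$.

A generic linear map $\ell:B\oplus V^S\to\mathbb C^{b-d}$ is surjective on $B$, and by the dimension hypothesis $0$ is isolated in $Y\cap\ker\ell$. Fix such a map and regard it as an invariant linear map on $B\times V$. Choose linear functions $t_1,\dots,t_d$ on $B$ that complete $\ell|_B$ to a coordinate system.

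Let $E_i=\operatorname{span}(\chi_1,\dots,\chi_i)$, with $E_0=0$, and define
$$D_i=\{q\in\mathcal Q: E(q)\cap E_i\subset E_{i-1}\}.$$
By (T3), $D_i$ is Zariski closed. The number of indices $i$ with $q\notin D_i$ is $\dim E(q)$. Therefore $\mathcal Q\setminus\bigcup D_i$ is the stable locus, and $\bigcap D_i$ is the image of the fixed locus. Let $\phi_i$ be the sum of the squared moduli of finitely many equations for $D_i$.

**Step 2: a perturbation.** Let $f_n$ be the Taylor polynomial of $f$ of degree $n\ge3$, and set
$$F=f_n+\varepsilon\Big(Q(w)+\sum_{i=1}^dt_ix_iy_i\Big).$$
Let $C_F\subset\mathcal Q$ be the closure of
$$\pi\{z\text{ stable}: d_vF(z)=0,\ \ell(z)=0\}.$$
This set is constructible, so its Zariski and Euclidean closures agree.

*Claim. For all small $\varepsilon\ne0$ and all $n\ge 3$, the variety $C_F$ contains $0$ and is smooth there. The $u_i$ are local coordinates, and locally $D_i\cap C_F=\{u_i=0\}$.*

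The matrix $F_{ww}(0)=f_{ww}(0)+\varepsilon Q''$ is invertible for small $\varepsilon\neq0$. So $\partial_wF=0$ has a unique local solution $w=w(t,x,y)$, and this solution is equivariant. Since the $\chi_i$ are independent, every invariant germ in $(t,x,y)$ is a germ in $(t,u)$. Substituting $w(t,x,y)$ thus turns $F$ and $\ell$ into germs $\bar F(t,u)$ and $\bar\ell(t,u)$. With $a_i=\partial\bar F/\partial u_i$, the remaining equations are
$$x_ia_i(t,u)=y_ia_i(t,u)=0,\qquad\bar\ell(t,u)=0 .$$
By (T1), a solution near $0$ is stable exactly when all $u_i\ne0$. The stable solutions near $0$ are therefore given by $a=\bar\ell=0$ and $u_1\cdots u_d\ne0$.

Write $w(t)=w(t,0,0)$. Then $a_i(t,0)$ is the value at $(t,0,0,w(t))$ of
$$F_{x_iy_i}-F_{x_iw}F_{ww}^{-1}F_{wy_i}.$$
Since $F_{x_iw}(0)$ and $F_{wy_i}(0)$ vanish,
$$a_i(t,0)=\varepsilon t_i+f_{x_iy_i}(t,0,0,w(t))+O(|t|^2),$$
and $a_i(0,0)=0$. Moreover,
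$$w'(0)=-(f_{ww}(0)+\varepsilon Q'')^{-1}f_{wt}(0).$$
So the Jacobian determinant of $(a,\bar\ell)$ with respect to $t$ at the origin is a rational function of $\varepsilon$, independent of $n$. As $\varepsilon\to\infty$ it is asymptotic to a nonzero multiple of $\varepsilon^d$. It is therefore not identically zero, and so it is nonzero for small $\varepsilon\ne0$.

We can thus solve $a=\bar\ell=0$ as $t=t(u)$. This gives an equivariant germ $\iota(x,y)\in B\times V$, with $\pi\iota(x,y)=\bar\iota(u)$ for some holomorphic germ $\bar\iota$. The $u_i$ are regular functions on $\mathcal Q$, so $\bar\iota$ is an embedding. By (T2), a stable orbit whose image is near $0$ has a representative near $0$. Hence the germ of $C_F$ at $0$ is the image of $\bar\iota$.

Finally, given $u$, choose $(x,y)$ with $x_i=y_i=0$ whenever $u_i=0$. The support of $\iota(x,y)$ lies in the span of the $\chi_i$ with $u_i\neq0$. By (T3), this span is exactly $E(\bar\iota(u))$. So $\bar\iota(u)\in D_i$ if and only if $u_i=0$. This proves the Claim.

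**Step 3: removing the perturbation.** Let $\mathcal K=\{q\in\mathcal Q:|q|\le R\}$. Take $R>0$ so small that the compact set $\mathcal M\cap\pi^{-1}\mathcal K$ lies in an open polydisc of convergence of $f$ and meets $Y\cap\ker\ell$ only at $0$. Take perturbations $F_j$ with $n_j\to\infty$ and $0\ne\varepsilon_j\to0$. Let $C_j$ be the irreducible component of $C_{F_j}$ through $0$.

Suppose that $q_j\in C_j\cap\mathcal K$ converge to $q$, possibly along a subsequence. Approximate each $q_j$ by the image of a stable solution, and lift it to $z_j\in\mathcal M$. By (T2), a subsequence converges to some
$$z\in\mathcal M\cap Z\cap\ker\ell,\qquad\pi(z)=q. \tag{1}$$
If $q\in\bigcap D_i$, then $z$ is a fixed point. Lemma 3.1 gives $z\in Y$, and so $q=0$.

It follows by compactness that there is a $\delta>0$ such that, for all large $j$,
$$C_j\cap\{|q|=R\}\cap\{\max_i\phi_i\le\delta\}=\varnothing .$$
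Lemma 2.1 now applies to $C_j$, with $p=0$ and $U=C_j\cap\{|q|<R\}$. It gives points $q_j\in C_j\cap\mathcal K$ with $\phi_i(q_j)=\delta/2$ for all $i$. A limit point $q$ of these lies in no $D_i$, so the point $z\in Z$ in (1) is stable. Letting $R\to0$ and using (T2) finishes the proof. ∎

## 4. The local model

We return to the setting of Theorem E, with $d\ge1$. By Richardson [Ri], a representation is irreducible if and only if it is stable for conjugation by $G$.

**Proposition 4.1.** *There is an $S$-invariant transversal $\mathcal N$ to the orbit of $\rho$, and a germ $f$ as in §3 with $b=mr$, such that $(\operatorname{Hom}(\Gamma,G)\cap\mathcal N,\rho)$ is equivariantly isomorphic to $(Z,0)$. Under this isomorphism:*

*(i) irreducible representations correspond to stable points;*

*(ii) at a point of $Z^S$, corresponding to $\rho':\Gamma\to L$, the weight-$\chi$ part of the kernel of the Hessian is isomorphic to $H^1(\Gamma;(\mathfrak g_\chi)_{\operatorname{Ad}\rho'})$, for each $\chi\neq0$.*

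The proof uses Casson's description of representations as a Lagrangian intersection, placed in the extended moduli space as in [MW]. We need three published results.

**Extended moduli space** (Jeffrey [Je], Huebschmann [Hu1]; see [Hu2] for complex groups). Let $\Sigma$ be a closed oriented surface of genus $g$. An invariant neighbourhood of $\operatorname{Hom}(\pi_1\Sigma,G)$ in $G^{2g}$ carries an invariant holomorphic symplectic form. Up to sign, its moment map is $J=\log\prod[a_i,b_i]$, where $\mathfrak g\cong\mathfrak g^*$ by the Killing form. At a representation, the form restricts on $Z^1(\pi_1\Sigma;\mathfrak g)$ to the cup product pairing.

**Regular elements** (Steinberg [St]). The fundamental characters define a submersion $\sigma:G^{\rm reg}\to\mathbb C^r$ whose fibres are conjugacy classes.

**Slices** (Luna [Lu]). At a point $\rho\in G^{2g}$ with closed orbit there is a smooth transversal $\mathcal N$, invariant under the stabilizer, with an equivariant local isomorphism to $T_\rho\mathcal N$. A point of $\mathcal N$ near $\rho$ is $G$-stable if and only if its image is stable for the stabilizer, or equivalently for its identity component.

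*Proof of Proposition 4.1.*

**Two Lagrangians.** Take a Heegaard splitting $M=H\cup_\Sigma W$ into a handlebody and a compression body. Then
$$\pi_1H=F_g,\qquad\pi_1W=(\mathbb Z^2)^{*m}*F_{g-m}.$$
Both groups are quotients of $\pi_1\Sigma$. Inside $G^{2g}$ we have
$$\operatorname{Hom}(\Gamma,G)=\Lambda\cap\operatorname{Hom}(\pi_1W,G),\qquad\Lambda=\operatorname{Hom}(\pi_1H,G)\cong G^g .$$

The map $(a,b)\mapsto(a,bab^{-1})$ is a submersion from $G^{\rm reg}\times G$ to $G^{\rm reg}\times_{\mathbb C^r}G^{\rm reg}$. Taking the preimage of the diagonal, the commuting pairs with $a$ regular form a manifold of dimension $\dim G+r$. Its tangent spaces are the spaces $Z^1(\mathbb Z^2;\mathfrak g)$, and it submerses onto $G^{\rm reg}$.

So $\operatorname{Hom}(\pi_1W,G)$ is smooth near $\rho$, and
$$\rho'\mapsto\big(\sigma\rho'(\mu_j)-\sigma\rho(\mu_j)\big)_j\in B=\mathbb C^{mr}$$
is a submersion. Its fibres $\Lambda_t$ are conjugation invariant and have dimension $g\dim G$. Their tangent vectors are the cocycles of $\pi_1W$ that restrict to coboundaries on every $\langle\mu_j\rangle$.

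The cup product pairing vanishes on classes that extend over $H$. On classes that extend over $W$, it is a sum of pairings on the boundary tori. On a torus, two classes that vanish on the same essential simple curve have zero product, because the torus is covered by two annuli parallel to that curve. Hence $\Lambda$ and all the $\Lambda_t$ are Lagrangian.

**Slicing.** Let $\mathcal N$ be Luna's slice and let $\mathfrak q=\mathfrak s^\perp$, so that $\mathfrak g=\mathfrak s\oplus\mathfrak q$. Put
$$\mathcal N_1=\{x\in\mathcal N:J(x)\in\mathfrak s\}.$$
The orbit has tangent space $O=\mathfrak q\cdot\rho$, which is isotropic. The $\mathfrak q$-component of $dJ_\rho$ is surjective, and its kernel is the symplectic orthogonal $O^\perp\supset O$. Thus $\mathcal N_1$ is smooth near $\rho$, with tangent space isomorphic to $O^\perp/O$, and so it is symplectic.

The manifolds $\Lambda$ and $\Lambda_t$ lie in $J^{-1}(0)$ and are transverse to $\mathcal N$. By a dimension count, $\Lambda'=\Lambda\cap\mathcal N$ and $\Lambda'_t=\Lambda_t\cap\mathcal N$ are Lagrangian in $\mathcal N_1$.

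If $\rho'$ is near $\rho$ and takes values in $L$, the Lie centralizer of $\rho'(\mu_j)$ is abelian and contains $\mathfrak s$. It therefore lies in $\mathfrak l$, so that
$$\operatorname{Ad}\rho'(\mu_j)-1\ \text{ is invertible on }\mathfrak g_\chi\quad(\chi\ne0). \tag{2}$$
In particular $Z^1(\mathbb Z^2;\mathfrak g_\chi)\cong\mathfrak g_\chi$ for each boundary torus. Hence each $\chi\neq0$ has multiplicity $(g-1)\dim\mathfrak g_\chi$ both in $V=T_\rho\Lambda'$ and in $T_\rho\Lambda'_0$. This also shows that $V\cong V^*$.

**The generating function.** There is an invariant Lagrangian subspace of $T_\rho\mathcal N_1$ transverse to both of these tangent spaces. In weight zero, take a generic Lagrangian subspace. For each pair $\pm\chi$, take a common complement in weight $\chi$ and its annihilator in weight $-\chi$.

The equivariant Darboux theorem then identifies $\mathcal N_1$ locally with $V\oplus V^*$, in such a way that $\Lambda'$ and $\Lambda'_t$ are graphs of closed invariant 1-forms on $V$. Write these forms as $df_0$ and $d_vf_1(t,\cdot)$, with primitives vanishing at $v=0$. Then $f=f_1-f_0$ is invariant, and $Z\cong\operatorname{Hom}(\Gamma,G)\cap\mathcal N$.

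This isomorphism and its inverse extend to equivariant germs between $B\times V$ and $T_\rho\mathcal N$: extend them arbitrarily, then average over the maximal compact subgroup of $S$. So (i) follows from (T1) and Luna's theorem.

The kernel of the Hessian at $\rho'$ is $T\Lambda\cap T\Lambda_t\cap T\mathcal N$. By (2), its weight-$\chi$ part is $Z^1(\Gamma;\mathfrak g_\chi)\cap T\mathcal N$. Since $\mathcal N$ is transverse to the orbit, this is a complement to $B^1(\Gamma;\mathfrak g_\chi)$ in $Z^1(\Gamma;\mathfrak g_\chi)$. This proves (ii). ∎

## 5. Proofs of Theorems E, B, C and A

**Proof of Theorem E.** If $d=0$, then $\rho$ is irreducible and there is nothing to prove. Let $d\geq1$.

Irreducible representations converging to $\rho$ can be conjugated into $\mathcal N$ so that they still converge to $\rho$. Proposition 4.1 and Lemma 3.1, with $F_j=f$, show that the resonant weights span.

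Conversely, suppose that they span, so that $0\in Y$. Let $\tilde Y\subset\operatorname{Hom}(\Gamma,L)$ be the set of representations whose resonant weights span. It is $L$-invariant, and it is Zariski closed by semicontinuity of $\dim H^1$. Consider the map
$$S\times\tilde Y\to\operatorname{Hom}(\Gamma,L),\qquad(s,\rho')\mapsto s^\varphi\rho' .$$
If $s^{-\varphi}\rho\in\tilde Y$, then by (b) there are $d$ independent weights $\chi$ of $\mathfrak g$ for which $\chi(s)$ lies in a fixed finite set. So the fibre over $\rho$ is finite, and (a) gives
$$d+\dim_\rho\tilde Y\le mr+\dim L-d .$$
By Proposition 4.1(ii), $Y=\tilde Y\cap\mathcal N$. Conjugation locally embeds $(\mathfrak l\cap\mathfrak q)\times Y$ in $\tilde Y$. Therefore
$$\dim_0Y\le\dim_\rho\tilde Y-(\dim L-d)\le mr-d .$$
Theorem 3.2 and Proposition 4.1(i) finish the proof. ∎

**Proof of Theorem B.** Here $S=L=T$ and $\operatorname{Hom}(\Gamma,T)=T^m$, so (a) holds. By Fox calculus, a nontrivial character $\omega\in(\mathbb C^*)^m$ has $H^1(\Gamma;\mathbb C_\omega)\ne0$ if and only if $\Delta_K(\omega)=0$. This identifies the resonant roots.

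The Laurent polynomial
$$\prod_\alpha\Delta_K(\alpha(g_1)z_1,\dots,\alpha(g_m)z_m)$$
is nonzero. It stays nonzero after substituting $z_j=z^{k_j}$ for suitable integers $k_j$. So (b) holds with $\varphi(\mu_j)=k_j$, and Theorem E applies.

For $\mathrm{SL}(n,\mathbb C)$, a set of roots $\epsilon_i-\epsilon_j$ spans exactly when the corresponding graph is connected. ∎

**Proof of Theorem C.** Since $\rho(\mu)$ is regular, the $\rho_i$ are pairwise non-isomorphic. So $L$ is the block diagonal subgroup, $d=k-1$, and the $\mathfrak g_\chi$ are the modules $\rho_i\otimes\rho_j^*$ with $i\ne j$. Condition (a) holds because
$$\dim_\rho\operatorname{Hom}(\Gamma,L)\le\sum_i(n_i^2+n_i-1)-1=(n-1)+\dim L-d .$$

Let $A=\rho_i\otimes\rho_j^*$. The group $H_0(\Gamma;A\otimes z^\varphi)$ vanishes at $z=1$ by Schur's lemma, and hence for all but finitely many $z$. Whenever it vanishes, the universal coefficient theorem shows that $H_1(\Gamma;A\otimes z^\varphi)\neq0$ if and only if $\Delta_{ij}(z)=0$. This homology group is dual to $H^1(\Gamma;A^*\otimes z^{-\varphi})$. That gives (b) and identifies the resonant weights. They span exactly when the graph is connected. ∎

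**Proof of Theorem A.** Since $\Delta_K(1)\neq0$, the element $\rho_\lambda(\mu)$ is regular. Theorem B gives irreducible representations $\rho_j\to\rho_\lambda$. We may assume that each $\rho_j(\mu)$ is diagonal.

Fix finitely many generators of $\Gamma$. The upper right entries of their images under $\rho_j$ tend to zero and are not all zero. Conjugate $\rho_j$ by a diagonal matrix so that the largest of these entries has modulus $1$. This shrinks the lower left entries. A subsequence then converges to an upper triangular representation with diagonal $\rho_\lambda$. It is diagonal on $\mu$ and not diagonal on some generator, so it is a non-abelian $\rho_\lambda^z$.

For the symmetric powers we argue as in [HM, Proposition 3.1]. An irreducible subgroup of $\mathrm{SL}(2,\mathbb C)$ that is not Zariski dense either normalizes a torus or is binary tetrahedral, octahedral or icosahedral. In the first case $\operatorname{tr}\rho_j(\mu)=0$, which is impossible for large $j$ because $\Delta_K(-1)\ne0$. The other cases give only finitely many irreducible characters, and these cannot converge to a reducible one. So for large $j$ the image of $\rho_j$ is Zariski dense, and $r_n\circ\rho_j$ is irreducible. ∎

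## 6. Proof of Theorem D

For a positive integer $k$, let $K_k$ be the two-bridge knot with continued fraction $2c_1-1/(2c_2-\cdots-1/2c_{10})$, where
$$(c_1,\dots,c_{10})=(-3,-24,12,24,\;k,\;-24,-12,-48,12,8).$$
It has a Seifert matrix with the $c_i$ on the diagonal, $1$ on the superdiagonal and $0$ elsewhere. Put $s^2=2-t-t^{-1}$. Up to a unit, $\Delta_{K_k}(t)$ is the tridiagonal determinant with diagonal entries $c_is$ and off-diagonal entries $-1$.

The vector
$$(v_1,\dots,v_{10})=(-4,1,2,1,\;0,\;-1,2,-1,2,3),\qquad v_0=v_{11}=0,$$
satisfies $v_{i-1}+v_{i+1}=c_iv_i/12$. So $\Delta_{K_k}(\lambda^2)=0$ when $\lambda^2+\lambda^{-2}=287/144$, and such a $\lambda$ has modulus $1$. We show that $K_k$ and $\lambda$ satisfy Theorem D for all large $k$.

### A recursion for traces

We use Markov maps on the Farey tree; compare [Bo, Ch]. On the four-punctured bridge sphere, essential simple curves $\alpha_e$ are indexed by primitive vectors $\pm e\in\mathbb Z^2$. Take a basis $e_0,e_1$ and put $e_{i+1}=2c_ie_i-e_{i-1}$. The knot group is obtained by killing $\alpha_{e_0}$ and $\alpha_{e_{11}}$.

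Killing $\alpha_{e_0}$ leaves a free group on two meridians $a,b$, which we orient to be homologous in the knot complement. Since $e_1\equiv e_{11}\pmod 2$, the curve $\alpha_{e_1}$ is null-homologous. So, up to conjugacy and inversion, $\alpha_{e_1}=ab^{-1}$ and $\alpha_{e_1-e_0}=ab$.

Consider an irreducible character close to that of $\rho_\lambda$. Write
$$s^2=4-(\operatorname{tr}a)^2,\qquad\xi^2=2-\operatorname{tr}ab^{-1},\qquad\zeta^2=2-\operatorname{tr}ab,$$
with $s$ and $\zeta$ close to $1/12$. Then $\xi^2+\zeta^2=s^2$. The number $\xi$ is small, and it is nonzero by irreducibility.

Define $y(e)$ by $y(e_0)=0$, $y(e_1)=\xi$, $y(e_1-e_0)=\zeta$, and
$$y(e+e')+y(e-e')=y(e)y(e')\quad\text{for every basis }e,e'.$$
The three values on each Farey triangle satisfy
$$x^2+y^2+z^2-xyz=s^2. \tag{3}$$
Consequently $X_e=2-y(e)^2$ satisfies
$$X_{e+e'}+X_{e-e'}+X_eX_{e'}=8-2s^2=2(\operatorname{tr}a)^2.$$
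This is the trace identity of the four-holed sphere, so by induction $X_e=\operatorname{tr}\alpha_e$. In particular $y(e_{11})=0$.

Let $U_j$, $j\in\mathbb Z$, be the polynomials with $U_{-1}=0$, $U_0=1$ and $U_{j+1}=yU_j-U_{j-1}$. For small $x,y$, let
$$z(x,y)=s+\frac{xy}2-\frac{x^2+y^2}{2s}+O_4$$
be the solution of (3) near $s$. Here $O_n$ denotes terms of order at least $n$ in the small variables. Put
$$\begin{aligned}\Psi_c(x,y)&=(-1)^{c-1}\big(zU_{2c-1}(y)-xU_{2c-2}(y)\big)\\&=z\Big(cy-\tfrac{c^3-c}6y^3+O(y^5)\Big)-x\Big(1-\tfrac{c^2-c}2y^2+O(y^4)\Big).\end{aligned}$$

The sequence $j\mapsto y(je_i-e_{i-1})$ satisfies the recursion of the $U_j$ with $y=y(e_i)$. Changing the signs of two values on a Farey triangle changes all other values only by signs. We may therefore choose $y_i=\pm y(e_i)$ so that $y_0=y_{11}=0$, $y_1=\xi$, and
$$y_{i+1}=\Psi_{c_i}(y_{i-1},y_i),\qquad y_{i-1}=\Psi_{c_i}(y_{i+1},y_i).$$
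The second equation comes from reading the same sequence backwards. Expanding, and substituting the linear relation into the cubic terms, gives
$$y_{i-1}+y_{i+1}-c_isy_i=-\frac{y_{i-1}^3+y_{i+1}^3+(3-s^2)y_i^2(y_{i-1}+y_{i+1})}{6s^2}+O_5. \tag{4}$$

### The two halves

Put $h=144s^2-1$. Run the linear part of (4) forwards from $y_0=0$, and backwards from $y_{11}=0$. This gives
$$\begin{aligned}y_4/y_1&=-\tfrac14+O(h),& y_5/y_1&=h^2,\\ y_6/y_{10}&=-\tfrac13+O(h),& y_5/y_{10}&=-64s\,h^2 .\end{aligned}$$
So we can use $y_4$ and $y_6$ as parameters for the two halves of the full recursion. Since $\Psi_c$ is odd,
$$y_5=y_4P(h,y_4^2)=y_6R(h,y_6^2), \tag{5}$$
where $P(h,w)$ and $R(h,w)$ are convergent real power series that do not depend on $k$. They satisfy
$$P(h,0)=-4h^2+O(h^3),\qquad R(h,0)=16h^2+O(h^3).$$

To find their terms linear in $w$, set $h=0$ and write $y_i=\tau v_i+O(\tau^3)$ on one half. Multiply (4) by $v_i$ and sum over that half. The left side telescopes to $v_4y_5$ for $1\le i\le4$, and to $v_6y_5$ for $6\le i\le10$. The right side is
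$$-\frac{4-s^2}{6s^2}\,\tau^3\sum v_iv_{i+1}(v_i^2+v_{i+1}^2)+O(\tau^5).$$
The sum is $-68+10+10=-48$ on the first half, and $-10-10-10+78=48$ on the second. Since $(4-s^2)/(6s^2)=575/6$, we obtain
$$P_w(0,0)=4600,\qquad R_w(0,0)=-4600 .$$

### Joining the halves

Put $w=y_4^2$. The middle equation $y_6=\Psi_k(y_4,y_5)$ gives $y_6=-y_4(1-\eta)$, where
$$\eta=\tfrac{4600k}{12}\,w+O_2$$
is a convergent power series in $(h,w)$. Since $\xi\ne0$, we have $y_4\neq0$. So (5) becomes
$$P(h,w)+(1-\eta)\,R\big(h,(1-\eta)^2w\big)=0 .$$
The linear terms cancel, leaving
$$12h^2+\alpha hw+\Big(\beta+\frac{4600^2}{4}k\Big)w^2+O_3=0, \tag{6}$$
with real constants $\alpha,\beta$ independent of $k$.

Fix $k$ so large that the quadratic part of (6) is positive definite. Then $(0,0)$ is an isolated real solution of (6). But a real-valued irreducible character near that of $\rho_\lambda$ has $h$ and $\xi^2$ real. It would therefore give a small real solution $(h,w)$ with $w\ne0$. Hence no such character exists in a sufficiently small neighbourhood. ∎
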